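\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\ol}{\overline}
\newcommand{\reg}{\mathrm{reg}}

\title{A kinetic equation for the box-ball system\\
with weakly broken integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The box-ball system with a carrier of time-dependent capacity is perturbed
  by rare local errors, which create and destroy solitons. For a ring of $N$
  boxes, errors of rate $1/N$ and independent random carrier capacities,
  generalized hydrodynamics with a collision term is derived in the limit
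  $N\to\infty$. The derivation is valid for all macroscopic times, all ball
  densities and every local error rule. The unknowns of the limiting equation
  are the laws of finitely many words, called ``tapes'', which record the
  arrangement of the solitons of each size. For the exchange rule an
  $H$-theorem is proved, and a particular solution shows that the equation does
  not close on the soliton densities, even when the initial state is a
  generalized Gibbs ensemble.
\end{abstract}

\section{Introduction}

The box-ball system (BBS) of Takahashi and Satsuma \cite{TS} is a cellular
automaton in which every finite state decomposes into solitons. It arises from a
discrete soliton equation by ultradiscretization \cite{TTMS}. It remains
integrable when the balls are moved by a carrier of finite capacity \cite{TM},
even if this capacity $M_t$ changes with the time $t$. Besides the Euler
representation, whose variables are the contents of the boxes, the BBS has a
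Toda representation, whose variables are the lengths of the runs of balls and of
empty boxes. The latter was found by Nagai, Takahashi and Tokihiro \cite{NTT},
and was extended to carriers by Maeda and Tsujimoto \cite{MT} and to box
capacities by Maeda \cite{Maeda}.

These results describe the exact rule. Here we ask what remains of the soliton
picture when the rule is followed only approximately. Let the balls have positive
density, and let each box suffer a local error with probability of order
$\varepsilon$ in each time step. An error changes the solitons near it, and after
$1/\varepsilon$ steps a positive fraction of all solitons has been hit. This
regime is called \emph{weak integrability breaking}. In the variables
$s=\varepsilon t$ and $x=\varepsilon n$, the density $m_k$ of solitons of size
$k$ is expected to obey a Boltzmann equation
\begin{equation}\label{eq:boltzmann}
  \partial_s m_k+\partial_x(v_km_k)=I_k
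\end{equation}
\cite{FGV,DBD,BDV}. The left-hand side is that of generalized hydrodynamics
\cite{CDY,BCDF}. The collision term $I_k$ is computed from the hypothesis that
the local state is at all times a generalized Gibbs ensemble (GGE) determined by
the densities \cite{LLR,BDD}.

Rigorous results concern the case $I_k=0$. For the BBS, the effective velocities
were obtained by Ferrari, Nguyen, Rolla and Wang \cite{FNRW} and a hydrodynamic
limit by Croydon and Sasada \cite{CS}; see \cite{KMP} for finite carriers.
Aggarwal and Nicoletti \cite{AN} have recently proved a hydrodynamic limit for
the Toda lattice, and they point out that the collision term for perturbations of
that model is an open problem. With weak noise, a linear Boltzmann equation has
been derived for the harmonic chain \cite{BOS}, whose modes do not interact. A
BBS with errors and finitely many balls is studied in \cite{KKLL}. We know of no
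derivation of an equation of the type \eqref{eq:boltzmann} for interacting
solitons at positive density.

Our aim is to give such a derivation for the BBS. The results are as follows.
\begin{itemize}
\item For carrier capacities at most $K$, a state is encoded by $K$ words, which
  we call \emph{tapes}. The carriers slide the tapes past each other, and an
  error rewrites a bounded piece of each tape. This leads to a nonlinear kinetic
  equation for the laws of the tapes, which has a global solution for Lipschitz
  initial data (Theorem~\ref{th:global}).
\item The perturbed BBS converges to this solution at every macroscopic time,
  together with all its local statistics (Theorem~\ref{th:main}). In particular
  \eqref{eq:boltzmann} holds, with an explicit collision term. Local equilibrium
  is proved and not assumed, and there is no smallness condition on the density
  or on the error rates.
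\item The usual closure of \eqref{eq:boltzmann} by a GGE of the soliton numbers
  is false for the BBS, even if it is correct initially
  (Theorem~\ref{th:exchange}).
\end{itemize}
The setting has three restrictions. The boxes have capacity one, the
perturbation is stochastic, and the capacities $M_t$ are chosen independently at
random. The last randomness may be arbitrarily weak, and it does not affect
integrability. For a carrier of capacity two it can be dispensed with
(Remark~\ref{rem:constant}).

The paper is arranged as follows. Section~\ref{sec:euler} defines the perturbed
system. In section~\ref{sec:toda}, we construct the tapes from the Toda
representation and describe the invariant measures. In
section~\ref{sec:kinetic}, we write down the kinetic equation and solve it. In
section~\ref{sec:derivation}, we derive it from the BBS.
Section~\ref{sec:exchange} treats particular solutions for the exchange rule,
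and section~\ref{sec:conclusion} lists the remaining problems.

\section{Euler representation of the BBS with a carrier and errors}
\label{sec:euler}

A \emph{state} is a sequence $U\in\{0,1\}^{\Z}$, where $U_n$ is the number of
balls in the $n$th box. We put $(\sigma^nU)_j=U_{n+j}$. A \emph{carrier} of
capacity $M$ for $U$ is a sequence $Z\in\{0,\dots,M\}^{\Z}$ satisfying the first
of the equations
\begin{equation}\label{eq:bbs}
  Z_{n+1}=\begin{cases}\min(Z_n+1,M)&\text{if }U_n=1,\\
  \max(Z_n-1,0)&\text{if }U_n=0,\end{cases}
  \qquad (T_MU)_n=U_n+Z_n-Z_{n+1}.
\end{equation}
When the carrier is unique, the second equation defines the time evolution $T_M$.
The map $T_0$ is the identity, and $T_1=\sigma^{-1}$ is the shift to the right.
A state on a ring of $N$ boxes is regarded as an $N$-periodic state. We always
take $N$ odd; then the carrier is unique by Lemma~\ref{lem:flow} below. On a ring
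with fewer than $N/2$ balls, the maps $T_M$ commute with each other \cite{KTT}.

An \emph{error rule} consists of an integer $r_0$ and arbitrary rates
$c(a,b)\ge0$, $a,b\in\{0,1\}^{r_0}$. It defines a continuous time Markov chain
on the ring: for each $n$, the word $a$ in the boxes $n,\dots,n+r_0-1$ is replaced
by $b$ at rate $c(a,b)$. We call this an error at $n$. The loss of a ball and the
exchange of two neighbouring boxes are examples.

Fix an integer $K\ge2$, and let $M_1,M_2,\dots$ be independent with
\[
  \mathbb P(M_t=M)=\theta_M>0\quad(1\le M\le K),\qquad \theta_1+\dots+\theta_K=1.
\]
The \emph{perturbed BBS} starts from a random or deterministic state $U^{(0)}$ on
the ring, independent of the capacities. We obtain $U^{(t+1)}$ from $U^{(t)}$ in
two stages:
\begin{enumerate}
\item Carrier process: apply $T_{M_{t+1}}$.
\item Error process: run the Markov chain of errors for a time $\varepsilon$.
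\end{enumerate}

The letter $C$ denotes constants which depend on $K$ and on the error rule. Once
a solution and a time interval have been fixed, they may depend on these too.
They never depend on $N$, or on the words $w$ and lengths $L,m$ used below.

\section{Toda representation and tapes}\label{sec:toda}

Call an adjacent pair $10$ a \emph{peak} and an adjacent pair $01$ a
\emph{valley}. In the Toda representation a state is written as
$\cdots1^{Q_j}0^{E_j}1^{Q_{j+1}}0^{E_{j+1}}\cdots$. Let $U'$ be the word obtained
by subtracting one from every $Q_j$ and $E_j$. It results from deleting all
peaks, and also from deleting all valleys. We identify its letters with the boxes
which survive the deletion of the peaks. This is the 10-elimination of
\cite{YYT,MIT}. The facts in this section are close to known ones
\cite{FNRW,FG,MSSS,OSS}; we prove them in the form we need.

Suppose that $U'$ is infinite in both directions, and call the place between
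$U'_i$ and $U'_{i+1}$ the $i$th \emph{gap}. Since peaks and valleys alternate,
\begin{equation}\label{eq:zeta}
\begin{split}
  \zeta_i&:=\#\{\text{peaks deleted at the gap }i\}-\one[U'_iU'_{i+1}=10]\\
  &\phantom{:}=\#\{\text{valleys deleted at the gap }i\}-\one[U'_iU'_{i+1}=01]
\end{split}
\end{equation}
is a nonnegative integer. It counts the solitons of size one in the gap. The
\emph{tape} of $U$ is the word
$\cdots\circ\bullet^{\zeta_i}\circ\bullet^{\zeta_{i+1}}\cdots$, in which the $i$th
symbol $\circ$ stands for $U'_i$. We recover $U$ by the substitution
\begin{equation}\label{eq:subst}
  \bullet\mapsto10,\qquad
  \text{the $i$th }\circ\mapsto
  \begin{cases}110&\text{if }U'_iU'_{i+1}=10,\\ U'_i&\text{otherwise},\end{cases}
\end{equation}
and every pair $(U',\zeta)$ occurs. The image of a symbol is its \emph{block}.

Put $U^{[0]}=U$ and $U^{[k]}=(U^{[k-1]})'$. We say that $U$ is \emph{regular} if
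each of $U^{[0]},\dots,U^{[K-1]}$ is infinite in both directions, and is either
constant or has infinitely many peaks on both sides. All states on a ring of odd
length are regular. For $k<K$, \emph{tape $k$} is the tape of $U^{[k-1]}$.
\emph{Tape $K$} is the word $U^{[K-1]}$ itself. The \emph{position} of a symbol is
the box of $U$ occupied by the first letter of its block, or by the symbol itself
on tape $K$. Tapes $2,\dots,K$ of $U$ are the $K-1$ tapes of $U'$, so we can argue
by induction on $K$.

\begin{lemma}\label{lem:flow}
  Let $U$ be regular and $1\le M\le K$. Then $U$ has exactly one carrier of
  capacity $M$, and $T_MU$ is regular. The letters of $U'$ and of $(T_MU)'$ can
  be numbered so that $T_M$ acts as
  \[
    (U',\zeta)\longmapsto(T_{M-1}U',\zeta).
  \]
  With this numbering, the $i$th letter moves one box to the left if the carrier
  of $U'$ drops a ball at $i$, and one box to the right otherwise.
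\end{lemma}

\begin{proof}
  The claim is clear if $M=1$ or $U$ is constant. Otherwise let $D_j$ be the load
  of a carrier arriving at the pair of runs $1^{Q_j}0^{E_j}$. The preceding box is
  empty, so $D_j\le M-1$. The carrier gets $u_j\ge1$ balls and drops $d_j\ge1$
  balls, where
  \[
    u_j=\min(Q_j,M-D_j),\qquad d_j=\min(E_j,D_j+u_j),\qquad D_{j+1}=D_j+u_j-d_j,
  \]
  and the pair becomes $0^{u_j}1^{Q_j-u_j+d_j}0^{E_j-d_j}$. These relations are
  preserved when one is subtracted from each of $Q_j,E_j,u_j,d_j,M$. Hence the
  carriers of capacity $M$ for $U$ correspond bijectively to those of capacity
  $M-1$ for $U'$, and there is exactly one by induction. The image of each pair
  contains one valley, there are no other valleys, and deleting them gives
  $T_{M-1}U'$. Regularity follows by induction.

  The new valley comes after $u_j-1$ surviving letters of the pair, whereas the old
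  peak came after $Q_j-1$. The letters in between are the balls which the carrier
  of $U'$ passes by. They move two boxes to the right, and the other letters stay.
  Deleting the peaks of $T_MU$ instead of its valleys moves each surviving $1$ one
  box to the left and each surviving $0$ one box to the right. The sum of these
  moves is as stated.

  Finally we compute the new $\zeta_i$ from the second line of \eqref{eq:zeta}.
  The new valley of a pair lies at the first gap of its run of balls, ends
  included, at which the carrier of $U'$ is full. If there is no such gap, it
  lies at the old peak.
  \begin{enumerate}
  \item Let the carrier of $U'$ not be full at the gap $i$. Then the new valleys
    at $i$ correspond to the old peaks at $i$. Also $T_{M-1}U'$ has a valley at $i$
    exactly when $U'$ has a peak there.
  \item Let it be full. Then $U'_i=1$ and $(T_{M-1}U')_{i+1}=1$. Each pair starting
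    at $i$ gives a new valley at $i$, and there are $\zeta_i$ such pairs. There is
    one more new valley exactly when the ball $U'_i$ was picked up, that is, when
    $T_{M-1}U'$ has a valley at $i$.
  \end{enumerate}
  In both cases $\zeta_i$ is unchanged.
\end{proof}

By iteration, $T_M$ carries every tape rigidly and changes only the positions of
its symbols. Here tape $K$ is shifted by one place within $U^{[K-1]}$ if $M=K$. A
symbol of tape 1 moves by at most three boxes. The number of symbols of a higher
tape which cross a bond of $U$ differs by at most one from the number which cross
the corresponding bond of $U'$. Hence \emph{at most $C$ symbols cross a given bond
in one step}.

A limit of carriers is a carrier. Thus $T_M$ and the displacements of the symbols
are continuous on the set of regular states, in the product topology.
Approximation by rings shows that $T_1,\dots,T_K$ commute on this set. The local
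rule \eqref{eq:bbs} is an involution, and regularity is invariant under
reflection. So $T_M$ has a continuous inverse, given by the carrier moving to the
left.

Consider a shift invariant law on the regular states. By the ergodic theorem, the
following quantities exist almost surely:
\begin{itemize}
\item $y_k(w)$: the frequency of the word $w$ on tape $k$; these numbers form an
  ergodic stationary law $y_k$, and we put $y=(y_1,\dots,y_K)$;
\item $\nu_k$: the number of symbols of tape $k$ per box;
\item $p_k$: the number of letters of $U^{[k]}$ per box, $0\le k\le K$;
\item $m_k$: the number of symbols $\bullet$ of tape $k$ per box if $k<K$, and the
  number of peaks of tape $K$ per box if $k=K$.
\end{itemize}
Thus $m_k$ is the density of solitons of size $k$ for $k<K$, and $m_K$ is the
density of all larger solitons. We have $p_{K-1}>0$. With
$\alpha_k=y_k(\bullet)/y_k(\circ)$ for $k<K$ and $\alpha_K=y_K(10)$, the
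substitution \eqref{eq:subst} gives
\begin{equation}\label{eq:dens}
  p_0=1,\qquad p_{k-1}-p_k=2\sum_{l=k}^Km_l,\qquad
  m_k=\alpha_kp_k\ \ (k<K),\qquad m_K=\alpha_Kp_{K-1}.
\end{equation}
Also $\nu_k=p_k+m_k$ for $k<K$, and $\nu_K=p_{K-1}$. Solving \eqref{eq:dens}
downwards from $p_{K-1}$ and normalizing expresses all densities as smooth
functions of $\alpha_1,\dots,\alpha_K$. We use these functions for every $K$-tuple
$y$ of stationary laws, ergodic or not, with $y_k(\circ)>0$ for $k<K$. Such a
tuple is called \emph{nondegenerate}. Since $\alpha_K\le1/2$, we have $p_K\ge0$,
and \eqref{eq:dens} implies
\begin{equation}\label{eq:bounds}
  \tfrac12p_{k-1}\le\nu_k\le p_{k-1},\qquad
  p_k\ge\tfrac12y_k(\circ)\,p_{k-1}\quad(k<K).
\end{equation}

For a nondegenerate tuple $y$ of ergodic laws, define a shift invariant law
$\mu_y$ recursively. If $K=1$, it is $y_1$. Otherwise, conditionally on the
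survival of the box $0$, the word $U'$ and tape 1 are independent, $U'$ has the law
$\mu_{(y_2,\dots,y_K)}$, and tape 1 has the law $y_1$ conditioned on a symbol
$\circ$ at the origin.

\begin{lemma}\label{lem:invariant}
  Let a law on the regular states be invariant under $T_1,\dots,T_K$. Then,
  conditionally on the frequencies $y$, it equals $\mu_y$.
\end{lemma}

\begin{proof}
  The frequencies are invariant, so we may assume that the law is ergodic for the
  action of $\Z^K$. Condition on the survival of the box $0$. The resulting Palm law
  of $(U',\zeta)$ is invariant under the simultaneous shift. It is also invariant
  under the maps of Lemma~\ref{lem:flow}, since these come from a bijection of the
  surviving letters which commutes with shifts. A set invariant under all these
  maps defines a $\Z^K$-invariant set of states, so the Palm law is ergodic.

  The map with $M=2$ shifts $U'$ alone. Hence the group acting is a direct product:
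  $T_1,\dots,T_{K-1}$ act on $U'$, and the shift acts on $\zeta$. The conditional
  law of $U'$ given $\zeta$ is invariant under the first factor. The ergodic
  component of $U'$ for this factor is invariant under both factors, and so it is
  constant. Thus $U'$ and $\zeta$ are independent with ergodic laws, and induction
  completes the proof.
\end{proof}

The \emph{effective velocities} are
\begin{equation}\label{eq:velocity}
  v_k(y)=\sum_{j=0}^{k-1}\frac1{p_j}\sum_{M=j+1}^K\theta_M\frac{p_M}{p_{j+1}},
  \qquad 0\le k\le K,
\end{equation}
where $p_K/p_K$ is read as $1$. By \eqref{eq:bounds}, $0\le\nu_kv_k\le K$.

\begin{lemma}\label{lem:flux}
  Under $\mu_y$, the mean net number of symbols of tape $k$ which cross a given
  bond under $T_M$, averaged over $M$ with the weights $\theta_M$, is $\nu_kv_k$.
\end{lemma}

\begin{proof}
  By linearity we may fix $M$ and put $\theta_M=1$. Take any law on the regular
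  states which is invariant under $T_1$ and $T_M$ and has constant frequencies. The
  flux per step, averaged over a long time, exists almost surely and does not depend
  on the bond. We show that it is $\nu_kv_k$. Primes refer to the Palm law of $U'$,
  which is invariant under $T_{M-1}$ as above and has $p'_j=p_{j+1}/p_1$.

  Let $\rho_M$ be the density of the balls dropped by the carrier. The proof of
  Lemma~\ref{lem:flow} gives $\rho_M=(1-p_1)/2+p_1\rho'_{M-1}$, and so
  $1-2\rho_M=p_M$ by induction. The mean displacement of the letters of $U'$ is
  therefore $1-2\rho'_{M-1}=p_M/p_1$. In each step the spatial average of their flux
  is $p_M$, so $p_Mt+o(t)$ of them cross a given bond in $t$ steps. By the spatial
  ergodic theorem at time $t$, these letters carry $\nu_kp_Mt/p_1+o(t)$ symbols of
  tape $k$, in probability. For $k\ge2$ we must add the flux relative to the letters
  of $U'$, which is $(\nu_k/p_1)v'_{k-1}$ by induction. The flux is thus
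  $\nu_k(p_M+v'_{k-1})/p_1$, and this equals $\nu_kv_k$ by \eqref{eq:velocity}.
\end{proof}

\section{Kinetic equation for the tapes}\label{sec:kinetic}

Let $U$ be regular and let $n$ be a box. Its \emph{head} on tape 1 is the symbol
whose block contains $n$, and its \emph{offset} is the place of $n$ in this block.
Its \emph{parent} is the letter of $U'$ belonging to the last $\circ$ which is not
after the head. Repeating this with the parent gives heads and offsets on tapes
$2,\dots,K-1$. The last parent is the head on tape $K$. The \emph{view} of radius
$r$ from $n$ consists of the offsets and of the words $w_1,\dots,w_K$ of length
$2r+1$ centred at the heads.

By \eqref{eq:subst}, a view of radius $r\ge K$ determines $U$ within distance $r-K$
of $n$. It also determines the lengths of the blocks of the heads. A view can occur
exactly when each offset fits into its block, and then
\begin{equation}\label{eq:product}
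  \mu_y(\text{the view from the box $0$ is }V)
  =\prod_{k=1}^K\frac{\nu_k}{p_{k-1}}\,y_k(w_k).
\end{equation}
Indeed, $w_1$ occurs $\nu_1y_1(w_1)$ times per box, the view from the parent is
independent of tape 1, and the offset selects one box. Induction gives
\eqref{eq:product}.

An error can change a carrier arbitrarily far away. The next lemma shows that on
the tapes it has finite range.

\begin{lemma}\label{lem:rewrite}
  There is a radius $r\ge K+r_0$ with the following property. An error at $n$
  replaces the word $w_k$ of the view from $n$ by a word which depends only on this
  view and on the error, and leaves the rest of tape $k$ unchanged. The remaining
  symbols keep their positions, except that the symbols $\bullet$ of one gap may
  each move to a neighbouring peak of that gap.
\end{lemma}

\begin{proof}
  We treat one elimination. Let a subword within distance $h$ of $n$ be replaced by
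  a word of length at most $h$, possibly of a different length. Cut out a piece of
  $U$ made of $O(h)$ whole blocks around the head, containing the subword with a
  margin of two letters. The cuts split no peak, either before or after the
  replacement. Hence the peaks and the surviving letters outside the piece are
  unchanged, and $U'$ changes by a replacement within distance $O(h)$ of the parent.

  By \eqref{eq:zeta}, $\zeta_i$ changes only in the gaps which meet the piece. For
  a gap inside the piece, the new value is read from the new piece. For a gap which
  extends beyond the piece, the increment of $\zeta_i$ is $O(h)$. It is determined
  by the old and new pieces and by the neighbouring letters of $U'$. All symbols
  $\bullet$ of a gap are alike, so this increment can be made within distance $O(h)$
  of the head. By \eqref{eq:subst}, the only other effect is that the first peak of
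  the leftmost of these gaps may gain or lose the status of a symbol $\bullet$.

  All these changes are determined by the offset and by neighbourhoods of size
  $O(h)$ of the head and of the parent. Applying this $K-1$ times proves the lemma.
\end{proof}

On a ring the same proof shows that an error changes each cyclic tape in at most
$C$ consecutive symbols, and that the displacements of the other symbols add up to
at most $CN$ boxes.

Fix this $r$ and put $\ell=2r+1$. For a word $a$ of length $\ell$ and a word $b$,
define
\begin{equation}\label{eq:rates}
  R_k(a,b;y)=\frac1{p_{k-1}}\sum c\,\prod_{l\ne k}\frac{\nu_l}{p_{l-1}}\,y_l(w_l).
\end{equation}
The sum is over all possible views with $w_k=a$ and all errors which rewrite $w_k$
into $b$, and $c$ is the rate of the error. Only finitely many $b$ occur. By
\eqref{eq:product}, under $\mu_y$ an occurrence of $a$ on tape $k$ is rewritten
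into $b$ at the mean rate $R_k(a,b;y)$. These rates are smooth functions of the
frequencies of words of length at most $\ell$, and $R_k\le C/p_{k-1}$.

Let $N_w(u)$ be the number of occurrences of $w$ in a word $u$, and let $|w|$ be the
length of $w$. For a stationary law $\lambda$ and rates $R$, put
\begin{align*}
  \cA_{a,b}\lambda(w)&=\sum_{|u|=|u'|=|w|-1}\lambda(uau')
  \bigl(N_w(ubu')-N_w(uau')\bigr),\\
  \cC(R,\lambda)&=\sum_{a,b}R(a,b)
  \bigl(\cA_{a,b}\lambda-(|b|-|a|)\,\lambda(a)\,\lambda\bigr).
\end{align*}
The last term accounts for the change in the length of the tape. Writing
$\cC_k(y)=\cC(R_k(y),y_k)$ and $\T=\mathbb R/\Z$, we arrive at the \emph{kinetic
equation}
\begin{equation}\label{eq:kinetic}
  \partial_sy_k+v_k(y)\,\partial_xy_k=\cC_k(y),\qquad
  k=1,\dots,K,\quad s\ge0,\quad x\in\T.
\end{equation}
For a difference $z$ of stationary laws we use the norms
\[
  \|z\|_m=\sum_{|w|=m}|z(w)|,\qquad\|z\|=\sup_{m\ge1}\frac{\|z\|_m}m .
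\]
The first is nondecreasing in $m$. The word ``Lipschitz'' refers to the second.

\begin{theorem}\label{th:global}
  Let $y^0$ be a Lipschitz function on $\T$ whose values are nondegenerate tuples of
  stationary laws. For every $S<\infty$, the equation \eqref{eq:kinetic} has a unique
  Lipschitz solution on $[0,S]\times\T$ with values in such tuples and with
  $y(0,\cdot)=y^0$.
\end{theorem}

No shocks form because the transport part is linearly degenerate; see \cite{HD} for
generalized hydrodynamics without collisions. We first solve the equation of one
tape with given rates.

\begin{lemma}\label{lem:tape}
  Let $R(s)$ be continuous nonnegative rates, supported on the above finite set of
  pairs, with sum at most $\ol R$. Then $\dot\lambda=\cC(R,\lambda)$ has a solution
  in the stationary laws for every initial law. If $\tilde\lambda$ is a solution for
  other such rates $\tilde R$, then
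  \[
    \|\lambda-\tilde\lambda\|(s)\le e^{C\ol Rs}
    \Bigl(\|\lambda-\tilde\lambda\|(0)+C\int_0^s|R-\tilde R|\Bigr).
  \]
\end{lemma}

\begin{proof}
  Take a word with the law $\lambda$, and mark each place independently with
  probability $h\ol R$. At each mark which has no other mark within distance $\ell$,
  rewrite the word $a$ starting there into $b$ with probability $R(a,b)/\ol R$. The
  expected numbers of occurrences per original place, divided by the expected length
  per original place, form a stationary law. Its value on $w$ is
  $\lambda(w)+h\,\cC(R,\lambda)(w)+O_w(h^2)$. Iterating and letting $h\to0$, we obtain
  a solution by the Arzel\`a--Ascoli theorem.

  For the estimate, sort the occurrences of words of length $m$ by the place of their
  first letter. Those starting $j$ places to the left of the rewritten word,
  $1\le j<m$, contribute $\ol R(P_j\lambda-\lambda)$ to $\sum R\cA_{a,b}\lambda$. Here
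  $P_j$ is a stochastic matrix: it takes a word of length $m+\ell$, rewrites it after
  the $j$th letter with the probabilities $R/\ol R$, and keeps the first $m$ letters.
  The occurrences starting inside $a$ or $b$ give a bounded number of further terms.
  Hence $z=\lambda-\tilde\lambda$ satisfies
  \[
    \frac{d}{ds}\|z\|_m\le\ol R(m-1)\bigl(\|z\|_{m+\ell}-\|z\|_m\bigr)
    +C\ol R\|z\|_{m+\ell}+Cm|R-\tilde R|.
  \]
  Since $\|z\|_m\le2$, near a time at which $z\ne0$ the norm $\|z\|$ is a maximum over
  finitely many $m$. For a maximizing $m$ we have $\|z\|_{m+\ell}-\|z\|_m\le\ell\|z\|$.
  Thus $\frac d{ds}\|z\|\le C\ol R\|z\|+C|R-\tilde R|$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:global}]
  Let $y^0_k(\circ)\ge\delta$, and let $\Lambda_0$ be the Lipschitz constant of $y^0$.
  Consider continuous fields $\tilde y(s,x)$ with $\tilde y_k(\circ)\ge\delta/2$ and
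  with Lipschitz constant at most $2\Lambda_0+1$ in $x$. For each $k$, solve
  $\dot x=v_k(\tilde y)$, and along these characteristics solve
  $\dot y_k=\cC(R_k(\tilde y),y_k)$ with the data $y^0_k$. By Lemma~\ref{lem:tape},
  for a time depending only on $\delta$ and $\Lambda_0$, the map $\tilde y\mapsto y$
  preserves this class and is a contraction in the uniform norm. Its fixed point is
  Lipschitz in $s$ too, because $\|\cC(R,\lambda)\|\le C\ol R$. This gives local
  existence and uniqueness. It remains to bound $1/y_k(\circ)$ and the Lipschitz
  constant $\Lambda(s)$ of $y(s,\cdot)$ on bounded time intervals.

  A rewriting can remove a symbol $\circ$ only if $a$ contains one, and then
  $y_k(a)\le y_k(\circ)$. So along a characteristic
  \[
    \frac d{ds}y_k(\circ)\ge-\frac C{p_{k-1}}\,y_k(\circ).
  \]
  Since $p_0=1$, induction on $k$ with \eqref{eq:bounds} bounds $y_k(\circ)$ and $p_k$,
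  $k<K$, from below. Hence the rates are bounded independently of $\Lambda$.

  Put $j_k=p_kv_k$. The formula \eqref{eq:velocity} gives
  $p_{K-1}(v_K-v_{K-1})=\theta_K$ and, for $1\le k<K$,
  $p_{k-1}(v_k-v_{k-1})-p_{k+1}(v_{k+1}-v_k)=\theta_k$. Together with \eqref{eq:dens},
  these yield
  \[
    j_0=0,\qquad j_{k-1}-j_k=2\sum_{l\ge k}m_lv_l-\sum_{M\ge k}\theta_M,\qquad
    p_{K-1}v_K=j_{K-1}+\theta_K .
  \]
  Let $X_k=\partial_sp_k+\partial_xj_k$ and $W_k=\partial_sm_k+\partial_x(m_kv_k)$. By
  \eqref{eq:kinetic}, $(\partial_s+v_k\partial_x)\alpha_k=O(1)$. Therefore
  \[
    X_0=0,\quad X_{k-1}-X_k=2\sum_{l\ge k}W_l,\quad
    W_k=\alpha_kX_k+O(1)\ \ (k<K),\quad W_K=\alpha_KX_{K-1}+O(1),
  \]
  with bounds independent of $\Lambda$. The recursion is that of \eqref{eq:dens} with a
  bounded source, so $X_k=p_kX_{K-1}/p_{K-1}+O(1)$. From $X_0=0$ we get $X_k=O(1)$ for
  all $k$.

  Thus $p=p_{\min(k,K-1)}$ satisfies $\partial_sp+\partial_x(pv_k)=O(1)$, and $p$ is
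  bounded above and below. Integrating between two characteristics of tape $k$, we see
  that their distance changes by at most a bounded factor. Lemma~\ref{lem:tape},
  applied to these two characteristics, gives
  $\Lambda(s)\le C\Lambda_0+C\int_0^s\Lambda$. Hence $\Lambda$ stays bounded.
\end{proof}

\section{Derivation of the kinetic equation from the BBS}\label{sec:derivation}

In the next theorem, we use the following objects:
\begin{itemize}
\item $\pi^t_N$: the law of $(n/N,\sigma^nU^{(t)})$ on $\T\times\{0,1\}^{\Z}$, where $n$
  is a uniformly chosen box of the ring;
\item $f_{k,w}$: the indicator that the box $0$ is the position of a symbol of tape $k$
  at which an occurrence of $w$ starts;
\item $g_{k,w}$: the sum, over the errors at $0$, of the rate times the change in the
  number of occurrences of $w$ on tape $k$.
\end{itemize}

\begin{theorem}\label{th:main}
  Let $y^0$ be as in Theorem~\ref{th:global}, and let $\ol y(s,x)$ be the solution of
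  \eqref{eq:kinetic} with these data. Let $\varepsilon=1/N$. Suppose that $\pi^0_N$
  converges weakly to a law under which, almost surely, $U$ is regular and has the
  frequencies $y^0(x)$. Then the following hold for every $s>0$, with
  $t=\lfloor s/\varepsilon\rfloor$.
  \begin{enumerate}
  \item For almost every $x$ the laws $\ol y_k(s,x)$ are ergodic, and $\pi^t_N$
    converges weakly to $dx\,\mu_{\ol y(s,x)}(dU)$.
  \item For all $k$, $w$ and continuous $\varphi$,
    \[
      \frac1N\sum_{n=1}^N\varphi(n/N)\,f_{k,w}(\sigma^nU^{(t)})\longrightarrow
      \int_\T\varphi(x)\,\nu_k(\ol y)\,\ol y_k(w)\,dx\qquad\text{in probability}.
    \]
    Likewise the ball density converges to $(1-p_{K-1})/2+p_{K-1}\ol y_K(1)$.
  \item The limits satisfy
    \begin{equation}\label{eq:conservation}
      \partial_s\bigl(\nu_k\ol y_k(w)\bigr)+\partial_x\bigl(v_k\nu_k\ol y_k(w)\bigr)
      =\mu_{\ol y}(g_{k,w}).
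    \end{equation}
  \end{enumerate}
  If $y^0$ does not depend on $x$, the same is true for every sequence
  $\varepsilon=\varepsilon_N\to0$.
\end{theorem}

The choices $w=\bullet$ for $k<K$ and $w=10$ for $k=K$ turn \eqref{eq:conservation}
into \eqref{eq:boltzmann}. The collision term is then a finite sum of products
\eqref{eq:product}. The initial tapes need not be independent. In
section~\ref{sec:exchange} we check the hypothesis for independent boxes with a
Lipschitz density profile.

The difficulty is that a limit of $\pi^t_N$ could be a mixture of different laws
$\mu_y$, and could give mass to irregular states. We exclude both by a Gronwall
inequality for the local deviation of the frequencies from $\ol y$. The argument is
modelled on weak-strong uniqueness for measure-valued solutions \cite{DiPerna} and
on the iteration used for Boltzmann hierarchies \cite{Lanford}.

We begin with two lemmas. Let $t_N\to\infty$, and suppose that $\pi_N^{t_N}$ converges
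to $dx\,\mu_x$. For almost every $x$, the law $\mu_x$ is shift invariant. Write
$\mu_x^{\reg}$ for its restriction to the regular states, and $\iota$ for the total
mass of the irregular states. If $G(x,U)$ is bounded and is continuous on the set
where $U$ is regular, Skorokhod's representation gives
\begin{equation}\label{eq:weak}
  \limsup_N\Bigl|\pi_N^{t_N}(G)-\int\mu_x^{\reg}(G)\,dx\Bigr|\le\iota\sup|G|.
\end{equation}
For $G\ge0$ it also gives $\liminf_N\pi_N^{t_N}(G)\ge\int\mu^{\reg}_x(G)\,dx$. These
facts and the two lemmas hold, with the same proofs, when $t_N$ is chosen uniformly
from $[0,S/\varepsilon]$ and $s=\varepsilon t_N$ is recorded with $x$. We then write
the limit as $ds\,dx\,\mu_{s,x}$, up to normalization, and the statements hold for
almost every $s$.

\begin{lemma}\label{lem:limit}
  For almost every $x$, the measure $\mu_x^{\reg}$ is invariant under $T_1,\dots,T_K$.
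\end{lemma}

\begin{proof}
  Pass to a subsequence along which the states at the times $t_N-j$, $j\ge0$, seen
  from the box $n$, converge in law jointly with $n/N$ and the capacities. In one step
  the errors miss a fixed window with probability tending to one. The maps
  $T_M^{\pm1}$ are continuous on the regular states. So in the limit, if one of two
  consecutive states is regular, then both are, and they are related by $T_M$.

  Hence, for every $j$, we have $\mu_x^{\reg}=P^j\mu^{(j)}$ with $P=\sum\theta_MT_M$ and
  a measure $\mu^{(j)}$ of mass at most one. Since the maps commute, $T_MP^j$ and
  $T_1P^j$ are averages of the maps $T_1^{i_1}\cdots T_K^{i_K}$ with shifted multinomial
  weights. These weights differ by $O(j^{-1/2})$ in total variation. Thus
  $T_M\mu_x^{\reg}=T_1\mu_x^{\reg}=\mu_x^{\reg}$.
\end{proof}

For a symbol $i$ of tape $k$, let $Y_i=Y_i^L(w)$ be the fraction of the places
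$i,\dots,i+L-1$ at which an occurrence of $w$ starts.

\begin{lemma}\label{lem:irregular}
  Fix $\delta>0$ and $L$. Let $B_k$ be the set of symbols of tape $k<K$ on the ring with
  $Y^L_i(\circ)<\delta/2$. Then $\iota\le C_\delta\liminf_NN^{-1}\sum_k\EE|B_k|$, where
  $C_\delta$ does not depend on $L$.
\end{lemma}

\begin{proof}
  Call a box \emph{blocked} if its head on some tape $k<K$ lies in a run of at least
  $2L$ symbols $\bullet$. A stationary random subset of $\Z$ is either empty or unbounded
  on both sides. Hence almost every irregular state has $U^{[k-1]}=\cdots1010\cdots$ for
  some $k<K$. In all regular states close enough to such a state, the box $0$ is blocked.
  So it suffices to show that at most $C_\delta\sum|B_k|$ boxes of the ring are blocked.

  At least half of the symbols in the long runs of tape $k$ belong to $B_k$. Their blocks
  therefore form a set of at most $4|B_k|$ letters of $U^{[k-1]}$, which is a union of
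  intervals of length at least $2L$.

  Now let $A$ be an interval of $U^{[l]}$ of length at least $2L$. Let $I$ be the interval
  of tape $l$ made of the symbols $\circ$ of $A$ and the symbols $\bullet$ following them.
  The sum of $Y_i(\circ)$ over all but the last $L$ symbols of $I$ is at most $|A|$. Hence
  \[
    \tfrac12|I|\le\frac2\delta|A|+|I\cap B_l|.
  \]
  The letters of $U^{[l-1]}$ with parent in $A$ form an interval whose length is between
  $2L$ and $3|I|$. Applying this for $l=k-1,\dots,1$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
  Fix $S$, and choose $\delta>0$ with $\ol y_k(\circ)\ge\delta$ on $[0,S]\times\T$. It is
  enough to prove the claims along a subsequence of any given subsequence.

  \emph{Step 1: the balance on the ring.} Fix $k$, a word $w$, an integer $L\ge|w|$ and a
  smooth function $\Phi(Y,s,x)$ on $[0,1]\times[0,S]\times\T$. Let $Nx_i$ be the position
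  of the symbol $i$, and put
  \[
    F_L=\frac1N\sum_{i\in\text{tape }k}\Phi(Y_i,s,x_i),\qquad
    [\Phi]=\sup\bigl(|\Phi|+|w||\partial_Y\Phi|+|\partial_s\Phi|+|\partial_x\Phi|\bigr).
  \]
  We evaluate $F_L$ on the state at the time $\lfloor s/\varepsilon\rfloor$. Apart from the
  explicit dependence on $s$, it changes in two ways.

  The carrier process leaves every $Y_i$ unchanged. Splitting each displacement into bonds,
  we see that it changes $F_L$ by
  \[
    \frac1{N^2}\sum_n\ \sum_{i\text{ crossing the bond }(n-1,n)}
    \pm\,\partial_x\Phi(Y_i,s,n/N)+O(N^{-2}).
  \]
  The inner sum has at most $C$ terms, and the sign is the direction of crossing.

  By Lemma~\ref{lem:rewrite}, an error removes and creates at most $C$ symbols. It changes
  at most $CL$ of the other $Y_i$, each by at most $C|w|/L$, and the changes of the $x_i$
  add up to at most $C$. So it changes $NF_L$ by at most $C[\Phi]$.

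  It follows that, for $s_1<s_2$,
  \begin{equation}\label{eq:balance}
    \EE F_L(s_2)-\EE F_L(s_1)=\int_{s_1}^{s_2}\EE\,G_{N,L}(s,n/N,\sigma^nU)\,ds+o(1),
    \qquad|G_{N,L}|\le C[\Phi],
  \end{equation}
  where $n$ is uniform and $G_{N,L}$ is the sum of the three contributions. The error
  contribution is evaluated during the error process. This does not affect the limit
  $\mu_{s,x}$, because the errors of one step rarely hit a fixed window. If states on the
  rings converge to a regular state, the displacements caused by an error at $0$ stay
  bounded. So $G_{N,L}$ converges to the function $G_L$ obtained by freezing the argument
  $x$ of $\Phi$.

  \emph{Step 2: the limit $L\to\infty$.} By Lemmas~\ref{lem:limit} and
  \ref{lem:invariant}, $\mu^{\reg}_{s,x}$ is a mixture of laws $\mu_y$. We compute
  $\lim_L\mu_y(G_L)$. By the ergodic theorem, $Y_i\to y_k(w)$ almost surely, uniformly for
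  $i$ within distance $2L$ of the head. With Lemma~\ref{lem:flux}, the contributions of the
  time dependence and of the carrier tend to
  $\nu_k\partial_s\Phi+\nu_kv_k\partial_x\Phi$, evaluated at $Y=y_k(w)$.

  Consider an error whose head is the symbol $0$. Let it change the length of the tape by
  $d$ and the number of occurrences of $w$ by $\Delta$. Near $0$ the number of terms of
  $F_L$ changes by $d$, which contributes $d\,\Phi+o(1)$ to $NF_L$. For all but
  $O(|w|)$ of the indices $-L\le i\le0$, the change of $LY_i$ is $\Delta$ minus the number
  of occurrences starting at the $d$ places pushed out of the right end of the window. For
  $d<0$, the occurrences drawn in are added instead. By the ergodic theorem, the average
  of this change over $i$ tends to $\Delta-d\,y_k(w)$. The remaining indices contribute
  $o(1)$. Hence the change of $NF_L$ tends to
  \[
    \bigl(\Delta-d\,y_k(w)\bigr)\,\partial_Y\Phi+d\,\Phi .
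  \]
  We multiply by the rate and average with \eqref{eq:product}, used with a radius large
  enough to determine $\Delta$. Bounded convergence gives
  \begin{equation}\label{eq:Glimit}
    \lim_L\mu_y(G_L)=\nu_k\bigl(\partial_s\Phi+v_k(y)\,\partial_x\Phi
    +\cC_k(y)(w)\,\partial_Y\Phi\bigr)+\gamma_k\Phi,
  \end{equation}
  where $\gamma_k=\nu_k\sum R_k(a,b;y)(|b|-|a|)y_k(a)$. By \eqref{eq:bounds}, we have
  $|\gamma_k|\le C$ and $\nu_k|\cC_k(y)(w)|\le C|w|$ for all nondegenerate $y$.

  \emph{Step 3: the Gronwall inequality.} Take $\Phi=(Y-\ol y_k(w;s,x))^2$, for which
  $[\Phi]\le C|w|$. This function is only Lipschitz in $(s,x)$. To apply Steps 1 and 2 we
  mollify $\ol y_k(w)$, and remove the mollification after the limits in $N$ and $L$. This
  is allowed because the mollified functions converge uniformly, and their derivatives
  converge boundedly and almost everywhere.

  By \eqref{eq:balance}, we may assume that $\EE F_L(s)$ converges uniformly in $s$ as
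  $N\to\infty$, for all $k$, $w$ and $L$. Put
  \[
    A_{k,w}(s)=\limsup_L\lim_N\EE F_L(s),\qquad
    D_m(s)=\max_{k,\ |w|\le m}A_{k,w}(s)\le1,
  \]
  and $z_{k,w}=y_k(w)-\ol y_k(w)$. The hypothesis gives $D_m(0)=0$. Let $\iota(s)$ be the
  irregular mass of $dx\,\mu_{s,x}$. For almost every $s$,
  \begin{equation}\label{eq:control}
    \int\mu^{\reg}_{s,x}(\nu_kz_{k,w}^2)\,dx\le D_{|w|}(s),\qquad\iota(s)\le CD_1(s).
  \end{equation}
  The first bound holds because $\Phi\ge0$. The second follows from
  Lemma~\ref{lem:irregular}, since for $w=\circ$ each symbol of $B_k$ contributes at least
  $\delta^2/4$ to $NF_L$.

  Since $\ol y$ solves \eqref{eq:kinetic}, the right-hand side of \eqref{eq:Glimit} is now
  \begin{equation}\label{eq:drift}
    2\nu_kz_{k,w}\Bigl(\cC_k(y)(w)-\cC_k(\ol y)(w)
    -\bigl(v_k(y)-v_k(\ol y)\bigr)\partial_x\ol y_k(w)\Bigr)+\gamma_kz_{k,w}^2 .
  \end{equation}
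  We estimate its integral in two cases.
  \begin{enumerate}
  \item Let $y_l(\circ)<\delta/2$ for some $l<K$. For the smallest such $l$,
    \eqref{eq:bounds} gives $\nu_l\ge1/C$, and so $\nu_lz_{l,\circ}^2\ge1/C$. By
    \eqref{eq:control} this case has mass at most $CD_1$. The expression \eqref{eq:drift}
    is at most $C|w|$.
  \item Let $y_l(\circ)\ge\delta/2$ for all $l<K$. Then all $\nu_l\ge1/C$, and $R_k$ and
    $v_k$ are Lipschitz functions of the frequencies of words of length at most $\ell$.
    Sorting the occurrences of $w$ by their place, we write $\cA_{a,b}\lambda(w)$ as a sum
    of at most $C|w|$ terms $\pm\lambda(u)$ with $|u|\le|w|+\ell$. Also
    $|\partial_x\ol y_k(w)|\le C|w|$. Hence \eqref{eq:drift} is bounded by a sum of at most
    $C|w|$ terms $C\nu_lz_{l,u}^2$ with $|u|\le|w|+\ell$.
  \end{enumerate}
  By \eqref{eq:weak}, the irregular states contribute at most $C|w|\iota(s)$ to the limit
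  of the integrand in \eqref{eq:balance}. Using \eqref{eq:control}, we conclude that
  \[
    D_m(s_2)\le D_m(s_1)+Cm\int_{s_1}^{s_2}D_{m+\ell}(s)\,ds .
  \]
  If all $D_m$ vanish at $s_1$, then $j$ iterations give
  \[
    D_m(s_2)\le\frac{C^j(s_2-s_1)^j}{j!}\prod_{i=0}^{j-1}(m+i\ell).
  \]
  This tends to zero as $j\to\infty$ when $C\ell(s_2-s_1)<1$. That condition does not
  involve $m$, so finitely many repetitions give $D_m=0$ on $[0,S]$ for all $m$.

  \emph{Step 4: conclusion.} Fix $s>0$, and let $dx\,\mu_x$ be a limit point of
  $\pi_N^{\lfloor s/\varepsilon\rfloor}$. The bounds \eqref{eq:control} hold for it as well.
  So almost every state is regular and has the frequencies $\ol y(s,x)$, which are
  therefore ergodic. Lemmas~\ref{lem:limit} and \ref{lem:invariant} give the first claim.

  For the second claim, replace $f_{k,w}$ by its average over $j$ consecutive boxes. This
  changes the sum by $o(1)$ as $N\to\infty$. Under $\mu_x$, the average tends to
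  $\nu_k\ol y_k(w)$ as $j\to\infty$, and convergence in $L^1$ follows. The ball density is
  treated in the same way, since each deleted peak contains one ball. The third claim
  follows from \eqref{eq:balance} and \eqref{eq:Glimit} with $\Phi=\varphi(s,x)Y$.

  If $y^0$ does not depend on $x$, neither does $\ol y$. We then take $\Phi$ independent
  of $x$, and the carrier process leaves $F_L$ unchanged. The relation $\varepsilon=1/N$ was
  used only for that term, and the proof is complete.
\end{proof}

\begin{remark}\label{rem:constant}
  We may allow $\theta_1=0$. The proof of Lemma~\ref{lem:limit} then shows that the measures
  $T_M\mu^{\reg}$, $2\le M\le K$, coincide. The time averaged limit also satisfies
  $P\mu^{\reg}_{s,x}=\mu^{\reg}_{s,x}$, so it is invariant under all $T_M$. Steps 1--3 use
  only this limit. Hence the second and third claims of Theorem~\ref{th:main} remain true,
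  and the convergence in the first holds after averaging in $s$. For $K=2$ this covers the
  autonomous BBS with $M_t=2$ for all $t$.
\end{remark}

\section{Particular solutions for the exchange rule}\label{sec:exchange}

Let $U$ be a stationary Markov chain in which a ball is followed by an empty box with
probability $q$, and an empty box by a ball with probability $e$, where $0<q,e<1$. The Toda
variables $Q_j$ and $E_j$ are independent and geometric. The gap after a letter $1$ of $U'$
contains $2j$ peaks and valleys in total with probability $(qe)^j(1-q)$, and $2j+1$ with
probability $(qe)^jq(1-e)$. The same holds after a letter $0$, with $q$ and $e$ interchanged.
Hence, as in \cite{FG}, the $\zeta_i$ are independent with
$\mathbb P(\zeta_i\ge j)=(qe)^j$. They are independent of $U'$, which is a Markov chain with
\[
  q'=\frac{q(1-e)}{1-qe},\qquad e'=\frac{e(1-q)}{1-qe}.
\]
So the chain is of the form $\mu_y$. Its tapes are Markov chains whose parameters are smooth
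in $(q,e)$, and thus $y$ is a locally Lipschitz function of $(q,e)$. In particular,
Theorem~\ref{th:main} applies to independent boxes with
$\mathbb P(U^{(0)}_n=1)=\rho(n/N)$, for every Lipschitz function $\rho\colon\T\to(0,1)$.

These chains are the Gibbs measures for the number of balls and the total number of
solitons. More generally, in the GGEs which give a weight to each soliton size, the $\zeta_i$
are independent and geometric \cite{FG}. The probability of $\zeta_i=0$,
\[
  P_0=\frac{y_1(\circ\circ)}{y_1(\circ)},
\]
then equals $1/(1+\alpha_1)$, which is a function of the soliton densities.

From now on the error rule is the \emph{exchange rule}: the contents of each pair of
neighbouring boxes are exchanged at rate one.

\begin{theorem}\label{th:exchange}
  Let $y(s)$ be a solution of \eqref{eq:kinetic} for the exchange rule which does not depend
  on $x$ and has ergodic initial laws.
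  \begin{enumerate}
  \item The entropy per box of $\mu_{y(s)}$ is nondecreasing. If it is constant on an
    interval, then $\mu_{y(s)}$ is a Bernoulli product measure there.
  \item The total soliton density $(1-p_1)/2$ evolves according to
    \begin{equation}\label{eq:p1}
      \frac{dp_1}{ds}=2-6p_1+4p_2P_0 .
    \end{equation}
  \item If $\mu_{y(0)}$ is the Markov chain with $e=q$, then
    \begin{equation}\label{eq:nonclosure}
      \frac d{ds}\Bigl(P_0-\frac1{1+\alpha_1}\Bigr)\Big|_{s=0}
      =\frac{q^2(1-2q)(2-3q)}{1-q}.
    \end{equation}
  \end{enumerate}
\end{theorem}

The closure by a GGE of the soliton numbers replaces $P_0$ by $1/(1+\alpha_1)$ in
\eqref{eq:p1}. For $q\ne1/2,2/3$, the formula \eqref{eq:nonclosure} shows that the solution
leaves this family at once, and that the true soliton densities violate the closed equation
for small $s>0$. By continuity, the same happens for nearby chains of ball density below
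$1/2$. The reason is that solitons of equal size never overtake each other, so the carriers
cannot erase the correlations which the errors create among them.

\begin{proof}
  By Theorem~\ref{th:main} the laws $y_k(s)$ are ergodic for all $s$. Let $h(s)$ be the
  entropy per box. Start the ring at the time $s_1$ from $N$ consecutive boxes of
  $\mu_{y(s_1)}$; its entropy $H$ is at least $Nh(s_1)$. The carrier process is an average of
  bijections and does not decrease $H$. During the error process, the law $\pi$ of the ring
  satisfies
  \[
    \frac{dH}{ds}\ge\sum_n\sum_U\Bigl(\sqrt{\pi(U^{n,n+1})}-\sqrt{\pi(U)}\Bigr)^2,
  \]
  where $U^{n,n+1}$ is the exchanged state. Fix a finite window containing the boxes $0$ and
  $1$, and let $\mathcal I$ be the inner sum with $n=0$, computed for the marginal on this
  window. By convexity, the right-hand side is at least $N$ times $\mathcal I$ of the shift
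  average of $\pi$. At a later time $s_2$, subadditivity and Theorem~\ref{th:main} give
  $\limsup H/N\le h(s_2)$. Hence
  \[
    h(s_2)-h(s_1)\ge\int_{s_1}^{s_2}\mathcal I(\mu_{y(s)})\,ds\ge0 .
  \]
  The integrand is continuous by \eqref{eq:product}. If $h(s_1)=h(s_2)$, it vanishes for
  every window, so $\mu_{y(s)}$ is exchangeable. Its ball density is not random, and de
  Finetti's theorem gives the first claim.

  Put $\omega_n=\one[U_n\ne U_{n+1}]$. An exchange acts on three consecutive values of
  $\omega$ by $010\leftrightarrow111$ or $110\leftrightarrow011$. The zeros of $\omega$
  correspond to the letters of $U'$. If $\kappa$ ones lie between two consecutive zeros, the
  gap has $\zeta=\lfloor\kappa/2\rfloor$, and $\kappa$ is even exactly when its two letters of
  $U'$ are equal. Per box, the number of gaps is $p_1$, the sum of the $\kappa$ is $1-p_1$, and
  the number of gaps with even $\kappa$ is $p_2$. By independence of $U'$ and $\zeta$, the
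  number with $\kappa=0$ is $p_2P_0$. The density of $010$ minus the density of $111$ is the sum
  per box of
  \[
    \one[\kappa=1]-\max(\kappa-2,0)=2-\kappa-2\cdot\one[\kappa=0],
  \]
  which is $3p_1-1-2p_2P_0$. The move $010\to111$ removes two zeros, so
  \eqref{eq:conservation} gives \eqref{eq:p1}.

  For $e=q$, the $\omega_n$ are independent with mean $q$. The moves $110\leftrightarrow011$
  are in balance, and $010\to111$ has the net rate $q(1-q)^2-q^3=q(1-2q)$. This move merges
  three gaps with $\kappa=A,1,B$ into one with $\kappa=A+B+3$. Here $A$ and $B$ are independent,
  and take the value $i\ge0$ with probability $(1-q)q^i$. Let $n_j$ be the number per box of gaps
  with $\zeta=j$. At $s=0$ we have $n_j=(1-q)(1-q^2)q^{2j}$ and
  \[
    \dot n_j=q(1-2q)\Bigl(\mathbb P\bigl(\lfloor\tfrac{A+B+3}2\rfloor=j\bigr)
    -2(1-q^2)q^{2j}-\one[j=0]\Bigr).
  \]
  In the same way $\dot p_1=\sum\dot n_j$ and $\dot m_1=\sum j\dot n_j$. The probability above
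  vanishes for $j=0$, and for $j\ge1$ it is
  $(1-q)^2\bigl((2j-2)q^{2j-3}+(2j-1)q^{2j-2}\bigr)$. Therefore $\dot n_j/n_j$ is an affine
  function of $j$ plus $\beta\,\one[j=0]$, where
  \[
    \beta=\frac{q(1-2q)}{n_0}\Bigl(\frac{(1-q)^2(2+q)}{q^3}-1\Bigr)
    =\frac{(1-2q)(2-3q)}{q^2(1-q)(1-q^2)} .
  \]
  The affine part is tangent to the geometric laws and does not contribute to
  \eqref{eq:nonclosure}. The other part contributes $\beta P_0(1-P_0)$ to the derivative of
  $P_0=n_0/p_1$, and $\beta P_0^2(1-P_0)$ to that of $1/(1+\alpha_1)$. The difference is
  $\beta P_0(1-P_0)^2$ with $P_0=1-q^2$, which is \eqref{eq:nonclosure}.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that the BBS with rare local errors is governed, at all macroscopic times, by
generalized hydrodynamics with a collision term. The hypothesis of a slowly varying equilibrium
state is correct when all word frequencies of the tapes are counted as conserved quantities. It
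is false when only the soliton numbers are counted. The proof rests on a symmetry of the Toda
representation, the subtraction of one from all run lengths and from the carrier capacity. This
symmetry makes the time evolution rigid on the tapes, while the errors keep a finite range.

Our theorem does not cover a constant carrier capacity $M\ge3$. In that case a limit measure is
known to be invariant only under $T_1$ and $T_M$, and Lemma~\ref{lem:invariant} does not apply.
We have also not proved that the solutions in section~\ref{sec:exchange} converge as
$s\to\infty$. For boxes of larger capacity, the expansion map of \cite{Maeda} may lead to suitable
tapes. For real Toda variables, where the soliton sizes are typically distinct, we expect the
kinetic equation to close on the density of sizes. These questions, and that of deterministic
perturbations raised in \cite{AN}, remain open.

\end{document}
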